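\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rme}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The dilute gas in a magnetic field]{The ground state energy of a dilute two-dimensional gas in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bosons or fermions in the plane, subject to a constant magnetic field $B$ and a repulsive pair potential of finite range $a$, possibly with a hard core. We prove that in the thermodynamic limit the ground state energy per particle, measured from the lowest Landau level, is
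\[
B\,(\rho a^2)^{(1+o(1))/\nu}
\]
when the filling factor $\nu=2\pi\rho/B$ and the gas parameter $\rho a^2$ tend to zero, in any relation to each other. Laughlin's wave functions thus give the correct leading exponent for the full Schr\"odinger operator. We also show that ground states have the short-distance correlations of these functions.

The results extend to potentials decaying like $\exp(-|x|^p)$ with $p>2$, with an extra factor $1-2/p$ in the exponent. For $p<2$ the exponent is instead that of a classical triangular crystal.
\end{abstract}

\maketitle

\section{Introduction}

In 1971 Schick \cite{Sch} found that a two-dimensional gas of bosonic hard discs of diameter $a$ has, at low density $\rho$, the ground state energy per particle
\begin{equation}\label{schick}
e(\rho)\simeq \frac{4\pi\rho}{|\ln(\rho a^2)|}.
\end{equation}
This was proved by Lieb and Yngvason \cite{LY2} for general repulsive potentials of short range. The next order is established in \cite{FGJMO}, and results for fermions can be found in \cite{LSS,LaS}.

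It is a basic question what takes the place of \eqref{schick} in a constant magnetic field $B>0$, or equivalently in a rapidly rotating gas. However weak the field is, it cannot be treated as a perturbation when $\rho\to0$, because the filling factor
\begin{equation}
\nu=2\pi\rho/B
\end{equation}
then tends to zero. The kinetic energy has a hugely degenerate ground state space, the lowest Landau level (LLL), and the particles can use this freedom to avoid each other. Placing them in Gaussian orbitals on a lattice already reduces the energy above the Landau level to $\rme^{-c/\nu}$. A second possibility is offered by Laughlin's functions \cite{Lau},
\begin{equation}\label{laughlin}
\Phi(z_1,\dots,z_n)=\mathrm{const}\cdot\prod_{i<j}(z_i-z_j)^k\prod_i \rme^{-B|z_i|^2/4},
\end{equation}
where $z_i\in\C$ is the position of particle $i$. They have filling factor $1/k$, and two particles come within a distance $a$ with a probability of roughly $(\rho a^2)^k$. This suggests the much smaller energy $(\rho a^2)^{1/\nu}$. The difficulty is to show that no other state does substantially better. Since the potential has a non-zero range, a competitor need not vanish exactly to any given order when two particles meet, and it need not lie in the LLL.

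The role of \eqref{laughlin} for short-range forces was recognized by Haldane \cite{H} and by Trugman and Kivelson \cite{TK}. For the full Schr\"odinger operator it was made rigorous by Lewin and Seiringer \cite{LS} for $k=2$, and by Seiringer and Yngvason \cite{SY} for every $k$. In \cite{SY} it is shown that, as $a\to0$, the spectrum on the scale $a^{2\ell}$, $\ell\ge1$, is that of Haldane's pseudo-potential in the angular momentum channel $\ell$. Here $\ell$ and the particle number are fixed, while in the dilute gas both are unbounded.

Several results hold for large systems within the LLL. Lieb, Rougerie and Yngvason \cite{LRY} proved the sharp density bound for states that vanish \emph{exactly} to order $k$ on the diagonals. A uniform spectral gap for the pseudo-potential at filling $1/3$ was recently obtained in \cite{OAI} and improved in \cite{Gao}. Computer-certified energy bounds at particular fillings are given in \cite{GW}. None of these results controls the limit $\nu\to0$ for a given potential, and to our knowledge even the order of magnitude of $\ln e(\rho)$ has remained open.

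In this paper we prove that
\begin{equation}\label{intro}
\ln\frac{e(\rho)}{B}\simeq\frac1\nu\,\ln(\rho a^2)
\end{equation}
for every repulsive potential of finite range and for either statistics. The main step is a lower bound. Dyson's lemma \cite{Dy,LY1}, as well as its magnetic versions in \cite{LS,SY}, trades kinetic energy and the potential of one scatterer for a softer potential. We need a version in which many scatterers act together. If a function in the LLL is very small near a scatterer, it must have many zeros there. By Jensen's formula it cannot afford more than $B/2\pi$ zeros per unit area without becoming small everywhere nearby. This mechanism is familiar from density theorems in the Bargmann space, see \cite{BS}. We turn it into an operator inequality by averaging Jensen's formula with a Yukawa kernel. The positive definiteness of that kernel then handles all particle configurations at once, so that no localization into boxes is needed.

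For potentials of infinite range the analogue of \eqref{intro} depends on their decay, and Gaussian decay separates a quantum regime from a classical one. The same borderline is known for one-particle problems, namely for magnetic Lifshitz tails \cite{E,HLW} and for eigenvalues accumulating at a Landau level \cite{RW}. This is the subject of Section~\ref{sec:tails}.

We stress that our results determine the logarithm of the energy to leading order. The upper and lower bounds differ by a double logarithm in the next term, and we do not know which of them is sharp. We also make no claim about long-range order, which a state with Laughlin correlations at short distances may well have.

\section{Model and main results}

Let $x^\perp=(-x^{(2)},x^{(1)})$ for $x\in\R^2$, and let
\begin{equation}
h=\big(-\mathrm i\nabla-\tfrac B2x^\perp\big)^2-B\ \ge0 .
\end{equation}
Let $v:\R^2\to[0,\infty]$ be measurable and radial, and not zero almost everywhere. Except where stated otherwise we assume that $v(x)=0$ for $|x|>1$, and we put $v_a(x)=a^{-2}v(x/a)$ for $a>0$. Hard discs of diameter $a$ are a special case. For a square $\Lambda$, the Hamiltonian
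\begin{equation}\label{ham}
H=\sum_{i=1}^Nh_i+\sum_{i<j}v_a(x_i-x_j)
\end{equation}
is defined by its quadratic form on those functions in $H^1_0(\Lambda^N)$ that have finite potential energy. Let $E(N,\Lambda)$ be the infimum of this form over normalized functions. These may be required to be symmetric, or antisymmetric, or be left unrestricted; all results hold in the three cases. We are interested in
\begin{equation}
e(\rho)=\lim_{|\Lambda|\to\infty}\frac{E(N,\Lambda)}N,\qquad N=\lceil\rho|\Lambda|\rceil .
\end{equation}
Our bounds apply to both the $\liminf$ and the $\limsup$, so the existence of the limit will play no role. The two dimensionless parameters are
\[
\nu=\frac{2\pi\rho}B\qquad\text{and}\qquad Y=\rho a^2 .
\]

\begin{theorem}\label{thm:main}
There are constants $c,C>0$, depending only on $v$, such that for $\nu\le c$ and $Y\le c$
\begin{equation}\label{main}
-C\Big(\frac{\ln|\ln Y|}\nu+|\ln Y|\Big)\le\ln\frac{e(\rho)}B-\frac{\ln Y}\nu\le C\Big(\frac1\nu+|\ln Y|\Big).
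\end{equation}
In particular, the ratio of the two sides of \eqref{intro} tends to $1$ as $\nu\to0$ and $Y\to0$.
\end{theorem}

\begin{remark}
For a fixed potential and a fixed field, \eqref{main} says that
\begin{equation}
\ln e(\rho)=-\frac B{2\pi\rho}\Big(|\ln\rho|+O(\ln|\ln\rho|)\Big)\qquad\text{as }\rho\to0 .
\end{equation}
The energy is thus smaller than $\rme^{-K/\nu}$ for every $K$. To leading order its logarithm depends neither on the potential nor on the statistics.
\end{remark}

\begin{remark}
No relation between $a$ and the magnetic length $B^{-1/2}$ is assumed. The theorem also covers the limit $B\to\infty$ at fixed $a$ and fixed small $\rho a^2$, where the higher Landau levels are indispensable if $v$ has a hard core. The term $|\ln Y|$ in the error corresponds to changing the exponent $1/\nu$ by a bounded amount. Such a term is to be expected, since the exponent in \eqref{laughlin} is an integer.
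\end{remark}

The second result concerns the structure of ground states. Let $t_i=\min_{j\ne i}|x_i-x_j|$. For normalized $\Psi$, the expected fraction of particles that have a neighbor closer than $r$ is
\begin{equation}
p_\Psi(r)=\frac1N\sum_{i=1}^N\int_{t_i<r}|\Psi|^2 .
\end{equation}

\begin{theorem}\label{thm:corr}
Fix $v$, $a$ and $B$. There are $c,C>0$ such that the following holds for $\nu\le c$ and all sufficiently large $\Lambda$. If $\Psi$ is normalized and $\langle\Psi,H\Psi\rangle\le2E(N,\Lambda)$, then
\begin{equation}\label{corr}
-\frac C\nu\ln|\ln(\rho r^2)|\le\ln p_\Psi(r)-\frac1\nu\ln(\rho r^2)\le\frac C\nu
\end{equation}
for all $r$ with $|\ln\nu|^C\le r\le c\rho^{-1/2}$.
\end{theorem}

At distances far beyond the range of the potential, and up to a small fraction of the mean spacing, the particles therefore avoid each other according to the power law $(\rho r^2)^{1/\nu}$ suggested by \eqref{laughlin}.

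\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:corr}}

By scaling we may take $B=2$. We write
\[
m=\frac1\nu=\frac1{\pi\rho},
\]
which need not be an integer. In Subsections~\ref{ss:pre}--\ref{ss:up} the potential is an arbitrary radial measurable function $v:\R^2\to[0,\infty]$, which takes the place of $v_a$ in \eqref{ham}, and all constants are universal. We identify $\R^2$ with $\C$ and write $D(y,r)$ for the open disc. A set is \emph{$r$-separated} if its points have mutual distances at least $r$.

\subsection{Preliminaries}\label{ss:pre}

Let $\psi\in H^1(\R^2)$ have compact support. With $\mathcal D=2\partial_{\bar z}+z$ one has $\langle\psi,h\psi\rangle=\|\mathcal D\psi\|^2$. The LLL is the kernel of $\mathcal D$ in $L^2(\R^2)$, and consists of the square integrable functions of the form $\rme^{-|z|^2/2}$ times an entire function. Throughout, $f$ denotes the projection of $\psi$ onto the LLL. Since the next Landau level lies at energy $4$,
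\begin{equation}\label{gap}
\|\psi-f\|^2\le\tfrac14\|\mathcal D\psi\|^2 .
\end{equation}

For each $y\in\C$ we can write $|f(y+w)|=\rme^{-|w|^2/2}|\sum_{j\ge0}c_jw^j|$, with coefficients depending on $y$. If $M_y(r)$ is the mean of $|f|^2$ over the circle $\partial D(y,r)$, then
\begin{equation}\label{M}
\rme^{r^2}M_y(r)=\sum_j|c_j|^2r^{2j},\qquad\|f\|^2=\pi\sum_jj!\,|c_j|^2 .
\end{equation}
In particular, $\rme^{r^2}M_y(r)$ is non-decreasing in $r$, and $f$ is bounded.

For a finite set $S\subset\C$ define
\begin{equation}
q_S(\psi)=\|\mathcal D\psi\|^2+\int\min\Big\{1,\sum_{y\in S}v(x-y)\Big\}|\psi(x)|^2dx .
\end{equation}
Given a normalized $\Psi\in H_0^1(\Lambda^N)$, let $\psi_i$ be $\Psi$ regarded as a function of $x_i$, extended by zero, and let $S_i=\{x_j:j\ne i\}$. Set
\begin{equation}\label{eps}
\eps(\Psi)=\frac1N\sum_i\int q_{S_i}(\psi_i)\prod_{j\ne i}dx_j\ \le\ \frac2N\langle\Psi,H\Psi\rangle .
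\end{equation}
We shall bound $\eps(\Psi)$ from below. The potential enters only through a radius $b>0$ and the two numbers
\begin{equation}\label{gammaL}
\gamma=\int_{b\le|x|\le2b}\min\{v(x),1\}\,\rme^{-|x|^2}dx,\qquad L=\ln\frac m{b^2}.
\end{equation}
We assume that $\gamma>0$, and note that $\gamma\le\pi$.

\begin{lemma}\label{lem:circ}
If $S'\subset S$ is $b$-separated, then
\begin{equation}
\sum_{y\in S'}\rme^{b^2}M_y(b)\le\frac{50}\gamma\,q_S(\psi).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde v=\min\{v,1\}\one_{\{b\le|x|\le2b\}}$. By the monotonicity in \eqref{M},
\[
\int\tilde v(x-y)|f(x)|^2dx\ge\gamma\,\rme^{b^2}M_y(b).
\]
At most $25$ points of $S'$ lie within distance $2b$ of any $x$. Hence $\sum_{y\in S'}\tilde v(x-y)\le25\min\{1,\sum_{y\in S}v(x-y)\}$. Now use $|f|^2\le2|\psi|^2+2|\psi-f|^2$ and \eqref{gap}.
\end{proof}

\subsection{Close pairs}

A single scatterer suffices to keep particles of low energy a small fraction of the mean spacing apart.

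\begin{lemma}\label{lem:close}
For $m\ge1$ and $b\le r\le\sqrt m/2$,
\begin{equation}\label{close}
p_\Psi(r)\le Cm\Big(\frac{4r^2}{b^2}\Big)^m\frac{\eps(\Psi)}\gamma+C\Big(\frac{4\rme^4r^2}m\Big)^m .
\end{equation}
\end{lemma}

\begin{proof}
Let $t=2r$, so that $b\le t\le\sqrt m$. For $j\le m$ we have $t^{2j}\le(t/b)^{2m}b^{2j}$, and for $j>m$ we have $t^{2j}\le(t^2/m)^mm^j$. Thus \eqref{M} gives
\[
\int_{D(y,t)}|f|^2\le\pi t^2\Big[\Big(\frac tb\Big)^{2m}\rme^{b^2}M_y(b)+\Big(\frac{t^2}m\Big)^m\rme^mM_y(\sqrt m)\Big].
\]
Averaging the monotonicity over the annulus with radii $\sqrt m$ and $2\sqrt m$, we get
\[
\rme^mM_y(\sqrt m)\le\frac{\rme^{4m}}{3\pi m}\int_{D(y,2\sqrt m)}|f|^2 .
\]
Let $S'$ be a maximal $r$-separated subset of $S$. The discs $D(y,t)$ with $y\in S'$ cover $\{x:\dist(x,S)<r\}$, and no point lies in more than $Cm/r^2$ of the discs $D(y,2\sqrt m)$. We sum over $S'$, apply Lemma~\ref{lem:circ}, and pass from $f$ to $\psi$ by \eqref{gap}. This gives
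\[
\int_{\dist(x,S)<r}|\psi|^2\le Cm\Big(\frac{4r^2}{b^2}\Big)^m\frac{q_S(\psi)}\gamma+C\Big(\frac{4\rme^4r^2}m\Big)^m\|\psi\|^2 .
\]
Take $\psi=\psi_i$ and $S=S_i$, integrate over the other variables, and average over $i$.
\end{proof}

\subsection{A Dyson lemma for many scatterers}

In this subsection and the next we assume $m\ge1$ and $L\ge40$. Define
\begin{equation}\label{par}
d^2=c_0m,\quad c_0=\frac{\rme^{-5}}{16},\qquad\kappa^2=\frac{40}{d^2L},\qquad\beta=\frac{c_0}{10}.
\end{equation}
Then $b<d/2$ and $\kappa d\le1$. With $K_0$ the modified Bessel function, let
\begin{equation}
g(x)=2K_0(\kappa|x|),\qquad\omega(x)=\frac{\kappa^2}{4\pi}\,g(x).
\end{equation}
Since $(-\Delta+\kappa^2)g=4\pi\delta$, we have $\hat\omega(p)=\kappa^2/(\kappa^2+p^2)$. Hence $\omega$ is a probability density, and
\begin{equation}\label{moment}
\int|x|^2\omega(x)\,dx=\frac4{\kappa^2}=\beta mL .
\end{equation}
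Moreover,
\begin{equation}\label{green}
g(\zeta)=\int\omega(w)\ln_+\frac{|w|^2}{|\zeta|^2}\,dw ,
\end{equation}
because both sides vanish at infinity and have Laplacian $4\pi(\omega-\delta)$. The formula
\[
\sqrt t\,\rme^tK_0(t)=\int_0^\infty\rme^{-s}s^{-1/2}(2+s/t)^{-1/2}ds
\]
shows that its left side increases with $t$. As $K_0$ is decreasing and $\kappa d\le1$, it follows that
\begin{equation}\label{harnack}
g(x-\zeta)\ge\rme^{-2|\zeta-y|/d}\,g(x-y)\qquad\text{if }|x-y|\ge2d,\ |\zeta-y|\le d .
\end{equation}

\begin{lemma}\label{lem:dyson}
Let $S'\subset S$ be $2d$-separated and let $T>0$. Define
\begin{equation}\label{W}
W(x)=\exp\Big(\frac TL\sum_{y\in S'}g(x-y)-\beta mL\Big)
\end{equation}
if $\dist(x,S')\ge2d$, and $W(x)=0$ otherwise. Then
\begin{equation}\label{dyson}
\int W|\psi|^2\le2\|\psi\|^2+Cm\,\rme^T\,\frac{q_S(\psi)}\gamma .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ with $\dist(x,S')\ge2d$. For $y\in S'$ put
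\[
\theta_y=\frac{g(x-y)}L,\qquad A_y=\{w:d/2<|w-y|<d\}.
\]
The annuli $A_y$ are disjoint. For $w\in A_y$, \eqref{harnack} and \eqref{par} give
\[
\omega(x-w)\ge\frac{10\,\rme^{-2}}{\pi d^2}\,\theta_y\ge\frac4{3\pi d^2}\,\theta_y=\frac{\theta_y}{|A_y|}.
\]
Therefore
\begin{equation}
d\mu(w)=\Big(\omega(x-w)-\sum_{y\in S'}\frac{\theta_y}{|A_y|}\one_{A_y}(w)\Big)dw
\end{equation}
is a non-negative measure, of total mass $1-\sum_y\theta_y$. In particular $\sum_y\theta_y\le1$, and hence $W\le\rme^T$.

Suppose that $f(x)\ne0$. Let $u=\ln|f|^2$, and let $u_y(R)$ be the mean of $u$ over $\partial D(y,R)$. Sums over $\zeta$ will run over the zeros of $f$, counted with multiplicity. Jensen's formula reads
\[
u(x)=u_x(R)+R^2-\sum_\zeta\ln_+\frac{R^2}{|\zeta-x|^2}.
\]
It shows that $u_x(R)\ge u(x)-R^2$, and $u$ is bounded above. We may therefore set $R=|w|$ and integrate against $\omega(w)\,dw$. By \eqref{moment} and \eqref{green},
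\begin{equation}\label{J1}
u(x)=\int\omega(x-w)u(w)\,dw+\beta mL-\sum_\zeta g(x-\zeta).
\end{equation}

Next we bound from below the contribution of the zeros near $y\in S'$. For $b\le R\le d$, Jensen's formula centered at $y$ gives
\[
u_y(R)-u_y(b)\le\sum_{\zeta\in D(y,d)}\lambda(|\zeta-y|),\qquad\lambda(s)=\ln\frac{d^2}{\max\{b,s\}^2}.
\]
For $0\le s\le d$ we have $\rme^{2s/d}-1\le(\rme^2-1)s/d$ and $(s/d)\ln(d^2/s^2)\le2/\rme$. Thus
\[
\rme^{2s/d}\lambda(s)\le\ln\frac{d^2}{b^2}+\frac{2(\rme^2-1)}\rme\le L+\ln c_0+5\le L .
\]
Together with \eqref{harnack}, this yields $g(x-\zeta)\ge\theta_y\lambda(|\zeta-y|)$ for $\zeta\in D(y,d)$. Averaging $R$ over the annulus $A_y$, we obtain
\begin{equation}\label{J2}
\sum_{\zeta\in D(y,d)}g(x-\zeta)\ge\theta_y\Big(\frac1{|A_y|}\int_{A_y}u-u_y(b)\Big).
\end{equation}

The discs $D(y,d)$ are disjoint and $g>0$, so we can insert \eqref{J2} into \eqref{J1}. After adding $T\sum_y\theta_y$ to both sides, the result is
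\[
u(x)+T\sum_y\theta_y-\beta mL\le\int u\,d\mu+\sum_y\theta_y\big(u_y(b)+T\big).
\]
The right side is an average with respect to a probability measure, composed of $\mu$ and of the uniform measures of mass $\theta_y$ on the circles $\partial D(y,b)$. By convexity of the exponential function,
\[
W(x)|f(x)|^2\le(\omega*|f|^2)(x)+\frac{\rme^T}L\sum_{y\in S'}g(x-y)M_y(b).
\]
This is trivially true also when $W(x)f(x)=0$. We integrate over $x$ and use $L^{-1}\int g=\pi d^2/10\le m$ and Lemma~\ref{lem:circ}, to get
\[
\int W|f|^2\le\|\psi\|^2+50\,m\,\rme^Tq_S(\psi)/\gamma .
\]
Finally, $\int W|\psi|^2\le2\int W|f|^2+2\rme^T\|\psi-f\|^2$, and \eqref{gap} completes the proof.
\end{proof}

\subsection{Lower bound}

To exploit \eqref{dyson} we must know that the exponent in \eqref{W} is large on average. This follows from Onsager's method of smearing out point charges \cite{O}.

\begin{lemma}\label{lem:ons}
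Let $|\Lambda|\ge m^4L$, and let $x_1,\dots,x_n\in\Lambda$ be $2d$-separated. Then
\begin{equation}
\frac1n\sum_{i\ne j}g(x_i-x_j)\ge\Big(1-\frac{20}L\Big)\Big(1-\frac1m\Big)\beta L\,\frac n{\rho|\Lambda|}-C\ln L .
\end{equation}
\end{lemma}

\begin{proof}
For measures $\sigma,\tau$ write $[\sigma,\tau]=\iint g(x-y)\,d\sigma(x)\,d\tau(y)$. This form is positive definite, since $\hat g>0$. Let $\sigma_i$ be the uniform probability measure on $\partial D(x_i,d)$, and let $I=I_0(\kappa d)$, with $I_0$ the modified Bessel function. The mean value property for $-\Delta+\kappa^2$ states that $(g*\sigma_i)(x)=I\,g(x-x_i)$ for $|x-x_i|\ge d$. Hence
\[
[\sigma_i,\sigma_j]=I^2g(x_i-x_j)\quad(i\ne j),\qquad[\sigma_i,\sigma_i]=2I\,K_0(\kappa d)\le C\ln L .
\]
Also $1\le I^2\le\rme^{\kappa^2d^2/2}=\rme^{20/L}$.

Let $\sigma=\sum_i\sigma_i$. Let $\tau$ be Lebesgue measure on the square $\Lambda'$ obtained by moving each side of $\Lambda$ outwards by $d+4\sqrt m/\kappa$. By \eqref{par} this distance is at most $m\sqrt L/50$, so $|\Lambda'|\le(1+\frac1{25m})^2|\Lambda|$. By \eqref{moment} and Chebyshev's inequality, $[\sigma,\tau]\ge n(1-\frac1{4m})\int g$. Moreover $[\tau,\tau]\le|\Lambda'|\int g$. The Cauchy--Schwarz inequality now gives
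\[
[\sigma,\sigma]\ge\Big(1-\frac1m\Big)\frac{n^2}{|\Lambda|}\int g .
\]
Since $\int g=4\pi/\kappa^2=\beta L/\rho$, the claim follows on subtracting the diagonal terms.
\end{proof}

\begin{proposition}\label{prop:low}
There are constants $m_0$, $L_0$ and $C$ with the following property. If $m\ge m_0$, $L\ge L_0$, $|\Lambda|\ge m^4L$ and $N\ge\rho|\Lambda|$, then every normalized $\Psi\in H^1_0(\Lambda^N)$ satisfies
\begin{equation}\label{low}
\eps(\Psi)\ge\gamma\exp\big(-mL-Cm\ln L-CL\big).
\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:close} with $r=2d$ gives
\[
p_\Psi(2d)\le Cm\,\rme^{mL}\eps(\Psi)/\gamma+C\rme^{-m}.
\]
If $p_\Psi(2d)>1/(2m)$ and $m_0$ is large, then $\eps(\Psi)\ge\gamma\rme^{-mL}/(Cm^2)$, which implies \eqref{low}. We may thus assume that $p_\Psi(2d)\le1/(2m)$. Call particle $i$ \emph{isolated} if $t_i\ge2d$. By Markov's inequality, with probability at least $1/2$ under $|\Psi|^2$ the number $n$ of isolated particles is at least $(1-1/m)N$.

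Let $S_i'$ consist of those points of $S_i$ that are at distance at least $2d$ from all other points of $S_i$. This set is $2d$-separated and does not depend on $x_i$. Let $W_i$ be the corresponding function \eqref{W}. We apply Lemma~\ref{lem:dyson} to $\psi_i$, integrate over the other variables, and average over $i$:
\begin{equation}\label{sumW}
\frac1N\int\sum_iW_i(x_i)\,|\Psi|^2\le2+Cm\,\rme^T\,\frac{\eps(\Psi)}\gamma .
\end{equation}

If particle $i$ is isolated, then $\dist(x_i,S_i')\ge2d$, and $S_i'$ is exactly the set of the other isolated particles. Consider a configuration with $n\ge(1-1/m)N$. By Lemma~\ref{lem:ons}, the mean of $\sum_{y\in S_i'}g(x_i-y)$ over the isolated particles is at least $\beta L(1-\eta)$, where
\[
\eta=C\Big(\frac1m+\frac{\ln L}L\Big).
\]
We take $m_0$ and $L_0$ so large that $\eta\le1/2$, and choose
\[
T=\frac{m(L+1)}{1-\eta}\le mL+Cm\ln L+CL .
\]
The mean of $\ln W_i(x_i)$ over the isolated particles is then at least $\beta T(1-\eta)-\beta mL=\beta m$. By convexity, $\sum_iW_i(x_i)\ge n\rme^{\beta m}\ge N\rme^{\beta m}/2$.

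The left side of \eqref{sumW} is consequently at least $\rme^{\beta m}/4$, which exceeds $3$ if $m_0$ is large. We conclude that $\eps(\Psi)\ge\gamma\rme^{-T}/(Cm)$, and \eqref{low} follows.
\end{proof}

\subsection{Upper bound}\label{ss:up}

The trial state consists of Laughlin droplets in disjoint discs. To cover most of $\Lambda$ by discs we use a quantitative version of the packing argument of Lieb and Lebowitz \cite{LL}.

\begin{lemma}\label{lem:pack}
There is an $\alpha>0$ such that, for every $t>0$, the unit square contains a finite family of disjoint open discs of radius at least $t$ that leaves an area of at most $(2t)^\alpha$ uncovered.
\end{lemma}

\begin{proof}
Up to a null set, the complement of the inscribed open disc is the union of the maximal dyadic squares that do not meet this disc. Let $\alpha_j$ be the total area of those with side $2^{-j}$, $j\ge1$. Their parents meet the boundary circle, so $\alpha_j\le C2^{-j}$. Also $\sum_j\alpha_j=1-\pi/4$. Hence $\sum_j\alpha_j2^{j\alpha}\le1$ for some $\alpha>0$.

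For $t\ge1/2$ we use the empty family. Let $t<1/2$, and suppose that the claim holds for all parameters that are at least $2t$. Take the inscribed disc, and in each of the above squares of side $2^{-j}$ take a rescaled copy of the family for the parameter $2^jt$. The uncovered area is at most $\sum_j\alpha_j(2^{j+1}t)^\alpha\le(2t)^\alpha$. The lemma follows by induction.
\end{proof}

\begin{proposition}\label{prop:up}
There is a constant $A$ with the following property. Let $m\ge4$, and let $k\in[m-3,m-1]$ be an integer, even for bosons and odd for fermions. Let $s\ge m$ and $0<r_0\le\sqrt k/2$, and assume that $v(x)\le\rme^{-|x|^2}$ for $|x|\ge s$. Put
\begin{equation}\label{J}
J=\frac{(4r_0^2)^k}{k!}+\frac1{k!}\int_{|x|>r_0}v(x)|x|^{2k}dx+\rme^{-s^2}.
\end{equation}
If $s^AJ\le1$, then $e(\rho)\le s^AJ$.
\end{proposition}

\begin{proof}
\emph{Two estimates for Laughlin's function.} Let $\Phi$ be the normalized function \eqref{laughlin} with $n$ particles, and let $\mathbb P$ and $\mathbb E$ refer to $|\Phi|^2$. As a function of $z_1$, $\Phi$ lies in the LLL and vanishes to order $k$ at $z_2$. In \eqref{M} with $y=z_2$, only terms with $j\ge k$ occur. For these, $r^{2j}/j!\le\rme^{r^2}r^{2k}/k!$. It follows that for every radial $F\ge0$
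\begin{equation}\label{pair}
\mathbb E\,F(z_1-z_2)\le\frac1{\pi k!}\int F(x)|x|^{2k}dx .
\end{equation}

The polynomial part of $\Phi$ has degree $k(n-1)$ in $z_1$. The law of $|z_1|^2$ is therefore a mixture of Gamma distributions with shape parameters $K\le kn$. By Chernoff's bound, such a variable exceeds $t\ge K$ with probability at most $(t/K)^K\rme^{K-t}\le\rme^{-(\sqrt t-\sqrt K)^2}$. Hence
\begin{equation}\label{tail}
\mathbb P\big(|z_1|\ge\sqrt{kn}+s\big)\le\rme^{-s^2}.
\end{equation}

\emph{One droplet.} Let $R_1=s^4$ and $R_2=s^{4+3/\alpha}$. Consider a disc $D(0,R)$ with $R_1\le R\le R_2$, and any particle number $n$ with
\[
1\le n\le n(R):=\lfloor(R-3s)^2/k\rfloor .
\]
Let $\vartheta$ be radial, equal to $0$ for $|x|\le r_0$ and to $1$ for $|x|\ge2r_0$. Let $\chi$ be radial, equal to $1$ for $|x|\le R-2s$ and to $0$ for $|x|\ge R-s$. Both are taken linear in $|x|$ in between. Put
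\[
\Theta=\min\Big\{\min_{i<j}\vartheta(z_i-z_j),\ \min_i\chi(z_i)\Big\}.
\]
The function $\Theta\Phi$ has the required symmetry. Since $\Theta$ is real and $\mathcal D_i\Phi=0$, its kinetic energy equals $\mathbb E|\nabla\Theta|^2$, as for the trial functions in \cite{LS,SY}. Almost everywhere,
\[
|\nabla\Theta|^2\le\frac2{r_0^2}\sum_{i<j}\one_{\{|z_i-z_j|<2r_0\}}+\sum_i\one_{\{|z_i|>R-2s\}} .
\]
By \eqref{pair}, $\mathbb P(|z_1-z_2|<2r_0)\le(4r_0^2)^{k+1}/(k+1)!$, which is at most $\min\{1,2r_0^2\}J$. By \eqref{tail}, $\mathbb P(|z_1|>R-2s)\le J$. Applying \eqref{pair} also to $F=v\one_{\{|x|>r_0\}}$, we find
\[
\langle\Theta\Phi,H\Theta\Phi\rangle\le4n^2J,\qquad\|\Theta\Phi\|^2\ge1-2n^2J .
\]
We have $n\le R_2^2$. If $A$ is large enough, the hypothesis $s^AJ\le1$ ensures that $\|\Theta\Phi\|^2\ge1/2$. The energy per particle of the normalized droplet is then at most $8R_2^2J$. A magnetic translation moves the droplet to any other center without changing its energy.

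\emph{Filling the square.} Tile the plane by squares of side $2R_2$, and apply Lemma~\ref{lem:pack} in each of them with $t=R_1/(2R_2)$. We obtain disjoint discs with radii in $[R_1,R_2]$ that cover at least the fraction $1-s^{-3}$ of each tile. Since $n(R)\ge(1-7s^{-3})R^2/k$, the number of particles that they can hold per unit area is at least
\[
\frac{1-8m^{-3}}{\pi(m-1)}>\frac1{\pi m}=\rho .
\]
For large $\Lambda$ we can thus distribute exactly $N$ particles among the discs contained in $\Lambda$, with at most $n(R)$ in a disc of radius $R$. The trial state is the symmetrized or antisymmetrized product of the droplets. Since the discs are disjoint, the (anti)symmetrization does not affect the energy.

Particles in different discs are at least $2s$ apart. At most $(t+2R_2)^2$ particles lie within distance $t$ of any point, because a disc of radius $R$ holds at most $R^2$ of them. The interaction of one particle with all other droplets is therefore at most
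\[
\sum_{j\ge0}(2s+j+1+2R_2)^2\rme^{-(2s+j)^2}\le CR_2^2\,\rme^{-s^2}.
\]
Altogether $e(\rho)\le CR_2^2J\le s^AJ$ for a suitable $A$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply the two propositions to $v_a$, noting that $a^2=\pi mY$.

Choose $b_0\in(0,1)$ and $v_0>0$ such that $v\ge v_0$ on a subset of positive measure of $\{b_0\le|x|\le2b_0\}$, and let $b=ab_0$. For small $Y$,
\[
\gamma\ge c\min\{1,a^2\}\,\rme^{-4a^2}\ge cY\rme^{-m},\qquad L=|\ln Y|-\ln(\pi b_0^2).
\]
Proposition~\ref{prop:low} and \eqref{eps} give the lower bound in \eqref{main}.

For the upper bound take $r_0=a$ and $s=m+|\ln Y|$. The integral in \eqref{J} vanishes, and $\rme^{-s^2}\le Y^m$. For large $m$ and small $Y$ we have $k\ge m/2$ and $r_0\le\sqrt k/2$. Using $k!\ge(k/\rme)^k$, we get $J\le2(8\pi\rme Y)^{m-3}$. Hence $s^AJ\le1$, and Proposition~\ref{prop:up} yields
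\[
\ln e(\rho)\le(m-3)\ln Y+Cm+A\ln(m+|\ln Y|).
\]
This implies the upper bound in \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Now $a$ is fixed, and so are the numbers $b$ and $\gamma$ of the previous proof. By Theorem~\ref{thm:main}, for large $\Lambda$ both $\eps(\Psi)$ and the kinetic energy per particle $K(\Psi)$ are at most $(C_1/m)^m$. Lemma~\ref{lem:close} then gives $p_\Psi(r)\le(Cr^2/m)^m$, which is the upper bound in \eqref{corr}.

For the lower bound we apply Proposition~\ref{prop:low} to the same function $\Psi$, but with the auxiliary potential $\one_{\{|x|<r\}}$ and with $b=r/2$. For this potential, \eqref{eps} equals $K(\Psi)+p_\Psi(r)$. In the stated range of $r$ we have $\gamma\ge\rme^{-m}$ and $L_0\le L=\ln(4m/r^2)\le\ln(4m)$. Thus
\[
K(\Psi)+p_\Psi(r)\ge\Big(\frac{r^2}{mL^{C_2}}\Big)^m
\]
for some constant $C_2$. If $r^2\ge2C_1(\ln4m)^{C_2}$, then $K(\Psi)$ is at most half of the right side. This proves the lower bound in \eqref{corr}.
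\end{proof}

\section{Extension to potentials of infinite range}\label{sec:tails}

In this section $B$ is fixed, and the pair potential in \eqref{ham} is a fixed radial measurable function $v:\R^2\to[0,\infty]$ whose support is unbounded. We write
\[
\ell=\Big(\frac2{\sqrt3\,\rho}\Big)^{1/2}
\]
for the spacing of the triangular lattice of density $\rho$.

\begin{theorem}\label{thm:tails}
The following statements hold as $\rho\to0$.
\begin{enumerate}
\item Let $p>2$, and suppose that $\rme^{-c_1|x|^p}\le v(x)\le\rme^{-c_2|x|^p}$ for large $|x|$, with $c_1,c_2>0$. Then
\begin{equation}\label{super}
-\frac C\nu\ln|\ln\nu|\le\ln e(\rho)-\Big(1-\frac2p\Big)\frac{\ln\nu}\nu\le\frac C\nu .
\end{equation}
\item Let $0<p\le2$. Suppose that $v$ has a positive lower bound on every bounded set, and that $|x|^{-p}\ln v(x)\to-\lambda$ as $|x|\to\infty$, with $0<\lambda<\infty$. If $p<2$, then
\begin{equation}\label{sub}
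\ln e(\rho)=-\lambda\,\ell^p\,(1+o(1)).
\end{equation}
If $p=2$, then $-C/\nu\le\ln e(\rho)\le-c/\nu$.
\end{enumerate}
The constants $c,C>0$ depend on $v$ and $B$.
\end{theorem}

In case (1) the energy comes from rare encounters at distances of order $\nu^{-1/p}$, much shorter than the mean spacing. In \eqref{sub} it comes from nearest neighbors at their typical distance.

\begin{proof}
We again take $B=2$.

(1) Choose $b=m^{1/p}$ in \eqref{gammaL}. Then $\gamma\ge\rme^{-Cm}$ and $L=(1-2/p)\ln m$, so Proposition~\ref{prop:low} gives the lower bound. In Proposition~\ref{prop:up} take $s=m$ and a fixed large $r_0$. Since $m-3\le k\le m-1$, we have $k!\ge C^{-m}m^m$ and
\[
\int_{|x|>r_0}v(x)|x|^{2k}dx\le\frac{2\pi}p\,c_2^{-(2k+2)/p}\,\Gamma\Big(\frac{2k+2}p\Big)\le C^mm^{2m/p}.
\]
Thus $J\le C^mm^{-(1-2/p)m}$, which gives the upper bound.

(2) Fix $0<\delta<1/3$. By Thue's theorem (see \cite{FT}), no packing of equal discs in the plane is denser than the triangular one. Hence, for large $\Lambda$, a $(1+\delta)\ell$-separated subset of $\Lambda$ has at most $N/(1+\delta)$ points. Deleting one point from each pair at distance less than $(1+\delta)\ell$ leaves such a subset. Every configuration therefore contains at least $\delta N/(1+\delta)$ such pairs. Since $h\ge0$,
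\begin{equation}\label{cl1}
e(\rho)\ge\frac\delta{1+\delta}\inf_{|x|\le(1+\delta)\ell}v(x)=\exp\big(-\lambda(1+\delta)^p\ell^p(1+o(1))\big).
\end{equation}

For the upper bound we occupy $N$ sites of a triangular lattice of spacing $(1-\delta)\ell$. At each site we use a magnetic translate of $\rme^{-|x|^2/2}$, cut off linearly between the radii $\delta\ell-1$ and $\delta\ell$. The supports are disjoint, and each normalized orbital has kinetic energy at most $C\rme^{-(\delta\ell-1)^2}$. Particles at sites $y\ne y'$ are at least $\frac{1-3\delta}{1-\delta}|y-y'|$ apart. Summing the interaction over the lattice gives
\begin{equation}\label{cl2}
e(\rho)\le C\rme^{-(\delta\ell-1)^2}+\exp\big(-\lambda(1-3\delta)^p\ell^p(1+o(1))\big).
\end{equation}
For $p<2$ the first term is negligible, and \eqref{sub} follows from \eqref{cl1} and \eqref{cl2} by letting $\delta\to0$ after $\rho\to0$. For $p=2$ we take $\delta=1/4$ and note that $\ell^2$ is proportional to $1/\nu$.
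\end{proof}

\end{document}
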